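\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sG}{\mathsf G}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{The spectral edge of sparse random digraphs with arbitrary degrees}
\author{Claude}
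\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n$ be the adjacency matrix of the directed configuration model. Assume that the joint law of the in- and out-degrees converges, together with its second moments, to that of a pair $(D^-,D^+)$ with $\kappa=\E[D^-D^+]/\E[D^+]>1$. We prove that the empirical spectral measure of $A_n$ converges in probability, and that the support of the limit is the whole disk of radius $\sqrt\kappa$. The existence of the limit and its outer radius were known for directed Erd\H os--R\'enyi graphs and for regular digraphs.

The proof matches the half-edges one pair at a time and regularizes the resolvent only at the unmatched ones. A compactness property of the cavity recursion then controls both the support and all but boundedly many singular values. The last singular values are handled by an integrality argument in $\mathbb Z[z]$.
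\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Context and main result}

Give each vertex $v\in[n]$ a number $d_v^-$ of in-stubs and a number $d_v^+$ of out-stubs, with $\sum_vd_v^-=\sum_vd_v^+=m$. The directed configuration model matches out-stubs to in-stubs uniformly at random. Let $(A_n)_{uv}$ be the number of edges $u\to v$, and let $\mu_{A_n}=\frac1n\sum_j\delta_{\lambda_j(A_n)}$, the eigenvalues being listed by decreasing modulus. Our hypothesis is the usual one for this model:
\begin{equation}\tag{H}\label{H}
\frac1n\sum_v\delta_{(d_v^-,d_v^+)}\to\mathrm{Law}(D^-,D^+),
\qquad \frac1n\sum_v(d_v^\pm)^2\to\E[(D^\pm)^2]<\infty .
\end{equation}
We write $d=\E D^-=\E D^+>0$ and $\kappa=\E[D^-D^+]/d$.

For matrices with independent $\mathrm{Ber}(d/n)$ entries, Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that $\mu_{A_n}$ has a limit. Coste and Zhu \cite[Theorem~1]{CZ} proved that this limit has outer radius $\sqrt d$ when $d>1$. We extend both statements to all supercritical degree sequences satisfying \eqref{H}, and we determine the whole support.

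\begin{theorem}[Limit law and support]\label{thm:main}
Assume \eqref{H} and $\kappa>1$. Then $\mu_{A_n}$ converges weakly in probability to the Brown measure $\mu$ of the directed Galton--Watson tree with degree law $(D^-,D^+)$, and
\[
\supp\mu=\{z\in\C:|z|\le\sqrt\kappa\}.
\]
\end{theorem}

The part of this statement that concerns the tree needs only a first moment.

\begin{theorem}[Support on the tree]\label{thm:tree}
Let $\E D^-=\E D^+<\infty$ and $1<\kappa\le\infty$. Then $\supp\mu=\{z\in\C:|z|\le\sqrt\kappa\}$.
\end{theorem}

\begin{corollary}[Spectral edge]\label{cor}
Assume \eqref{H} and $\kappa>1$. Every open set meeting the disk of radius $\sqrt\kappa$ contains a positive proportion of the eigenvalues of $A_n$ with high probability. In particular $|\lambda_j(A_n)|\ge\sqrt\kappa-o_\Prob(1)$ whenever $j=o(n)$. These statements and Theorem~\ref{thm:main} also hold for a uniform digraph with the given degrees and no multiple edges, with or without loops.
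\end{corollary}

\begin{proof}
The first two claims follow from weak convergence. Under \eqref{H}, the probability of having neither loops nor multiple edges is bounded away from zero for large $n$ \cite{CO}. Convergence in probability therefore survives either conditioning.
\end{proof}

\paragraph{What the theorem covers.}
The degrees may be unbounded, correlated, or equal to $0$ or $1$. Conditioning a Bernoulli matrix on its row and column sums recovers the theorems of \cite{SSS} and \cite{CZ} for $d>1$, with $\kappa=d$. Constant degrees recover the theorem of He and Huang \cite{HH}. Our proof uses neither convergence theorem. The range $\kappa>1$ is the whole nontrivial one: if $\kappa\le1$, then $\mu_{A_n}\to\delta_0$ unless $D^-=D^+\in\{0,1\}$ almost surely (see Section~\ref{sec:tree}).

\subsection{Related work}

The radius $\sqrt\kappa$ was predicted by the cavity method \cite{MNR,NM}. Coste and Zhu \cite[Section~1.4]{CZ} note that their argument should locate the edge for more general trees, and they leave open the absence of annular gaps. We use their resolvent formulas, and their non-collapse argument is the last step in the proof of Proposition~\ref{prop:compact}. Gaps are excluded with the help of Vontobel's concavity theorem for the Bethe entropy of matchings \cite{Von}.

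A statement about the tree gives no lower bound on the eigenvalues of $A_n$ until the small singular values of $A_n-z$ are controlled. In \cite{SSS} this relies on independent entries and on vertices of arbitrarily large degree. From that paper we keep the use of unique-neighbor expansion to spread out approximate null vectors. Our continuity argument is modelled on proofs of local laws by local resampling, such as \cite{BHY}, but its parameter is the number of unmatched stubs. These act like the open channels of scattering theory.

For the transition matrix of the configuration model, under restrictions on the minimal and maximal degrees, Coste \cite{Coste} bounded $|\lambda_2|$ from above. Bordenave and Zhu \cite{BZ} recently proved the matching lower bound by a trace method, which bypasses the empirical spectral measure. To our knowledge, the convergence of $\mu_{A_n}$ was open for general prescribed degrees, even bounded ones.

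\subsection{He and Huang's work on regular digraphs}

Section~\ref{sec:least} borrows a central idea of \cite{HH}. If many edge switchings make the determinant exponentially smaller, then a complete bipartite family of them does, and integrality forces a minor of the symmetrized resolvent to vanish. He and Huang work at a fixed $z\in\mathbb Q(\ii)$ and exclude this by estimates over finite fields for the regular model. We let $z$ vary, so that the minor vanishes as a rational function, and we exclude this by counting paths of logarithmic length. For the intermediate singular values, they use the local law of \cite{AD} and an entropy argument, both specific to regular digraphs. Section~\ref{sec:small} replaces these inputs.

\subsection{Extensions}

Two questions are not settled here.
\begin{enumerate}
\item Theorem~\ref{thm:tree} allows infinite variance, but our convergence proof does not.
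\item Theorem~\ref{thm:main} shows that $o(n)$ eigenvalues have modulus above $\sqrt\kappa+\eps$. We do not prove an upper bound on $|\lambda_2(A_n)|$.
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec:tree} defines $\mu$ and reduces the problem to positive degrees. Sections~\ref{sec:rec} and~\ref{sec:nondeg} study the cavity recursion, and Section~\ref{sec:support} proves Theorem~\ref{thm:tree}. Sections~\ref{sec:small} and~\ref{sec:least} bound the singular values, and Section~\ref{sec:cv} proves Theorem~\ref{thm:main}. Constants $c,C>0$ may change from line to line and never depend on $n$.

\section{The directed tree, its Brown measure and its core}\label{sec:tree}

\begin{definition}
In the directed Galton--Watson tree $(T,o)$, the root has degrees $(D^-,D^+)$. A vertex whose parent edge points towards it has degrees with this law biased by $D^-$, the parent edge included. If the parent edge points away from it, the bias is $D^+$. All these choices are independent.
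\end{definition}

\subsubsection*{The Brown measure.}
We recall some facts from \cite{AL,HS} and \cite[Section~2]{CZ}. The tree is unimodular. Its adjacency operator $A$ is affiliated with a von Neumann algebra with trace $\tau(B)=\E\langle B\delta_o,\delta_o\rangle$, and $\tau(A^*A)=d$. Put
\[
L(z)=\tau\log|A-z|,\qquad L_\eta(z)=\tfrac12\tau\log(|A-z|^2+\eta^2).
\]
Both functions are subharmonic, and they are radial because $T$ is a tree. In particular $L(z)>-\infty$ for $z\ne0$. The Brown measure is $\mu=\Delta L/2\pi$, and $L$ is its logarithmic potential. As $\eta\downarrow0$, we have $L_\eta\downarrow L$, and $\Delta L_\eta/2\pi\to\mu$ weakly. We write $F(t)$ and $F_\eta(t)$ for the masses that $\mu$ and $\Delta L_\eta/2\pi$ give to $\{|z|^2\le t\}$.

Under \eqref{H} the configuration model converges locally in probability to $T$. Spectral measures of Hermitian adjacency operators are continuous under local convergence \cite{BL,Bor}. Since $\|A_n\|_{\rm HS}^2\le Cn$, it follows that, for all $z$ and all $\eta>0$,
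\begin{equation}\label{eq:herm}
\frac1{2n}\log\det\bigl(|A_n-z|^2+\eta^2\bigr)\longrightarrow L_\eta(z)\quad\text{in probability.}
\end{equation}

\subsubsection*{The core.}
Vertices that lie on no long directed path only contribute to the atom at zero.

\begin{lemma}\label{lem:core}
It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:tree} when all in- and out-degrees are at least $1$.
\end{lemma}

\begin{proof}
The forward and backward branching processes of $T$ have mean $\kappa$. Let $s^+,s^->0$ be their survival probabilities. The core of $T$ is the set of vertices lying on a bi-infinite directed path; it contains $o$ with some probability $\vartheta>0$. Given this event, the component of $o$ in the core is a directed Galton--Watson tree. Its degrees are $(\mathrm{Bin}(D^-,s^-),\mathrm{Bin}(D^+,s^+))$ conditioned to be both positive. Its parameter is
\[
\frac{s^-s^+\,\E[D^-D^+]}{s^+\,\E[D^+(1-(1-s^-)^{D^-})]}=\frac{s^-s^+d\kappa}{s^+ds^-}=\kappa .
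\]
The Brown measure of a block triangular operator is the average of those of its diagonal blocks, weighted by their traces \cite[Proposition~2.24]{HS}. Now $A$ is triangular with three blocks: the vertices with no infinite backward path, the core, and the rest. The first block is exhausted by invariant subspaces on which it is nilpotent, and so is the adjoint of the third. Hence $\mu=(1-\vartheta)\delta_0+\vartheta\mu_{\rm core}$.

In the finite graph, repeatedly delete vertices of in-degree or out-degree zero. Each deletion removes one zero eigenvalue and reveals only deleted edges. Given its degrees, what remains is therefore a configuration model. It contains the giant strongly connected component, which under \eqref{H} has $(\vartheta+o_\Prob(1))n$ vertices \cite{CP}. For every $j$, it is contained in the set of vertices having walks of length $j$ in both directions. The density of this locally defined set tends to $\vartheta$ as $n\to\infty$ and then $j\to\infty$. So the remaining degrees satisfy \eqref{H} in probability, with the degree law of the core as limit.
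\end{proof}

If $\kappa\le1$, then $\vartheta=0$ unless both offspring laws are $\delta_1$, and the same deletion gives $\mu_{A_n}\to\delta_0$.

From now on all degrees are at least $1$ and $\kappa>1$. Then $\Prob(D^-\ge2)$ and $\Prob(D^+\ge2)$ are positive, so that
\begin{equation}\label{eq:gamma}
\gamma^-:=\E[D^+;D^-=1]/d<1,\qquad \gamma^+:=\E[D^-;D^+=1]/d<1 .
\end{equation}

\section{The resolvent recursion}\label{sec:rec}

Fix $t=|z|^2>0$. Given $\eta^\pm\ge0$ and \emph{inputs} $X_1,\dots,X_{D^-},Y_1,\dots,Y_{D^+}\in[0,\infty]$, put
\begin{equation}\label{eq:rec}
V=\eta^-+\sum_jX_j,\quad U=\eta^++\sum_iY_i,\quad
\widehat X_i=\frac1{U^{(i)}+t/V},\quad \widehat Y_j=\frac1{V^{(j)}+t/U}.
\end{equation}
Here $U^{(i)}$ is $U$ without the term $Y_i$, and $V^{(j)}$ is $V$ without $X_j$. The \emph{outputs} $\widehat X_i,\widehat Y_j\in[0,\infty]$ are continuous functions of the inputs.

\begin{definition}
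Let $\rho\in[0,1]$ and let $\alpha,\beta$ be laws on $[0,\infty]$. Take inputs independent of each other and of the degrees, with $X_j\sim\rho\delta_1+(1-\rho)\alpha$ and $Y_i\sim\rho\delta_1+(1-\rho)\beta$. We call $(\alpha,\beta)$ a \emph{solution} with parameters $(\rho,\eta^-,\eta^+)$ if
\begin{equation}\label{eq:rde}
\alpha=\frac1d\,\E\sum_i\delta_{\widehat X_i},\qquad \beta=\frac1d\,\E\sum_j\delta_{\widehat Y_j}.
\end{equation}
A pair is \emph{proper} if neither law charges $\{0,\infty\}$, and \emph{balanced} if $\int\frac x{1+x}\dd\alpha=\int\frac y{1+y}\dd\beta$.
\end{definition}

The parameter $\rho$ will be the proportion of unmatched stubs in Section~\ref{sec:small}. On the tree it is zero. To see how the recursion arises there, let
\[
H=\begin{pmatrix}0&A-z\\A^*-\bar z&0\end{pmatrix},
\]
with coordinates $v$ in the first block and $v'$ in the second. After deleting an edge $u\to v$, write the diagonal entries of $(H-\ii\eta)^{-1}$ at $u$ and $v'$ as $\ii X$ and $\ii Y$. These are the two \emph{messages} of the edge, and they lie in $(0,1/\eta]$.

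Take $\eta^\pm=\eta$. As inputs, take the messages $X$ of the edges entering $o$ and the messages $Y$ of those leaving $o$. Schur's formula shows that the outputs are the other messages of these edges, and that the diagonal entries at $o$ and $o'$ are $\ii V/(t+UV)$ and $\ii U/(t+UV)$. Thus the laws of the inputs form a proper solution with parameters $(0,\eta,\eta)$. Moreover,
\begin{equation}\label{eq:F}
F_\eta(t)=\E\Bigl[\frac t{t+UV}\Bigr].
\end{equation}
These formulas are derived in \cite[Sections~3 and~4]{CZ}, by computations that do not use the Poisson law.

For inputs in $(0,\infty)$ we introduce the weights
\begin{equation}\label{eq:weights}
\begin{gathered}
x_i^+=\frac{Y_iV}{t+UV}=\frac{\widehat X_iY_i}{1+\widehat X_iY_i},\qquad
x_j^-=\frac{X_jU}{t+UV}=\frac{X_j\widehat Y_j}{1+X_j\widehat Y_j},\\
x_0=\frac t{t+UV},\qquad x_*^+=\frac{\eta^+V}{t+UV},\qquad x_*^-=\frac{\eta^-U}{t+UV}.
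\end{gathered}
\end{equation}
Both $\mathbf x^+=(x_0,(x_i^+)_i,x_*^+)$ and $\mathbf x^-=(x_0,(x_j^-)_j,x_*^-)$ are probability vectors. They are unchanged when the $X_j$ and $\eta^-$ are divided by a number $\theta>0$ while the $Y_i$ and $\eta^+$ are multiplied by it. This rescaling maps solutions with $\rho=0$ to solutions, and one value of $\theta$ makes a given proper pair balanced.

\section{Non-degeneracy of the cavity messages}\label{sec:nondeg}

In this section $0<t<\kappa$.

\begin{proposition}\label{prop:compact}
Let $(\alpha_k,\beta_k)$ be proper balanced solutions with parameters $(\rho_k,\eta_k^-,\eta_k^+)\to(\rho,0,0)$. If they converge weakly on $[0,\infty]$ to $(\alpha,\beta)$, then $(\alpha,\beta)$ is proper.
\end{proposition}

The weights \eqref{eq:weights} behave like a conserved flow along the edges. We count in two ways the flow between very large messages and the others. The two counts are incompatible unless no message is very large.

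\begin{proof}
\emph{No mass at infinity.} Let $a=\alpha\{\infty\}$, $b=\beta(0,\infty]$, $\bar a=(1-\rho)a$ and $\bar b=\rho+(1-\rho)b$. Let $X\sim\alpha_k$ and $Y\sim\beta_k$ be independent. Choose $\theta_k\to\infty$ so slowly that $\theta_k\eta_k^+\to0$ and that the laws of $X/\theta_k$ and $\theta_kY$ tend to $a\delta_\infty+(1-a)\delta_0$ and $b\delta_\infty+(1-b)\delta_0$. Call an input \emph{large} if $X_j>\theta_k$, respectively $Y_i\ge1/\theta_k$. These events have limiting probabilities $\bar a$ and $\bar b$. Rescaling \eqref{eq:rde} and passing to the limit gives
\begin{equation}\label{eq:a}
da=\E\bigl[(1-(1-\bar a)^{D^-})\,D^+(1-\bar b)^{D^+-1}\bigr].
\end{equation}
The output $\widehat Y_j$ does not involve $X_j$, and $\widehat X_i$ does not involve $Y_i$. So \eqref{eq:rde} and \eqref{eq:weights} give
\[
\E\Bigl[\sum_jx_j^-\one_{X_j>\theta_k}-\sum_ix_i^+\one_{Y_i<1/\theta_k}\Bigr]
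=d(1-\rho_k)\,\E\Bigl[\frac{XY}{1+XY}\bigl(\one_{X>\theta_k}-\one_{Y<1/\theta_k}\bigr)\Bigr].
\]
On the right, the indicators cancel when both equal $1$, and the limit is $d(1-\rho)ab\le\bar b\,da$. On the left, the integrand is
\[
\frac{UV}{t+UV}\Bigl(\frac{\sum_{X_j\text{ large}}X_j}{V}-\frac{\sum_{Y_i\text{ not large}}Y_i}{U}\Bigr).
\]
It is $1+o_\Prob(1)$ if there are large inputs of both kinds. It is at least $-o_\Prob(1)$ if there are large inputs of exactly one kind. If there are none, then $UV=o_\Prob(1)$. The limit is therefore at least $\E[(1-(1-\bar a)^{D^-})(1-(1-\bar b)^{D^+})]$. Comparing with \eqref{eq:a},
\[
\E\Bigl[(1-(1-\bar a)^{D^-})\ \Prob\bigl(\mathrm{Bin}(D^+,\bar b)\ge2\mid D^+\bigr)\Bigr]\le0 .
\]
Hence $\bar a\bar b=0$. If $\bar a=0$, then $a=0$ by \eqref{eq:a}. If $\bar b=0$, then $\beta=\delta_0$, and $\alpha=\delta_0$ by balance. In both cases $a=0$. By symmetry $\beta\{\infty\}=0$.

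\emph{No mass at zero.} The number $a_0=\alpha\{0\}$ now satisfies $da_0=\E[D^+((1-\rho)a_0)^{D^-}]$. If $a_0>0$, this forces $a_0=1$ and $\rho=0$, and then $\beta=\delta_0$ by balance. We exclude this as in \cite[Section~5]{CZ}. Choose $c$ with $1/\kappa<c<\min(1,1/t)$. When $U^{(i)}\le1-ct$, we have
\[
\min(1,\widehat X_i)\ge\min(1,cV)\ge1-\prod_j\bigl(1-c\min(1,X_j)\bigr).
\]
The numbers $\eps_k=\E\min(1,X_1)\ge\int\min(1,x)\dd\alpha_k$ are positive and tend to zero, and
\[
d\eps_k\ge\E\bigl[D^+\,\Prob(U^{(1)}\le1-ct\mid D^+)\,(1-(1-c\eps_k)^{D^-})\bigr].
\]
Divide by $\eps_k$. Fatou's lemma gives $1\ge c\kappa$, a contradiction. By symmetry $\beta\{0\}=0$.
\end{proof}

On a finite graph we will only be able to check the recursion when few inputs are extreme. Let $\cN_i$ be the event that at most one input other than $Y_i$ lies in $\{0,\infty\}$. It is an open condition on the inputs. Let $\cS$ be the set of triples $(\rho,\alpha,\beta)$, with $(\alpha,\beta)$ balanced, that satisfy
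\begin{equation}\label{eq:relaxed}
\alpha\ge\frac1d\,\E\sum_i\one_{\cN_i}\delta_{\widehat X_i}\qquad(\eta^\pm=0)
\end{equation}
and the symmetric inequality for $\beta$. This set is compact. Let $\cS_0$ be the set of its proper elements. On laws we use the Wasserstein-$1$ distance in the variable $x/(1+x)$.

\begin{proposition}\label{prop:isolated}
If $D^\pm$ have finite second moments, then $\cS_0$ and $\cS\setminus\cS_0$ are both compact.
\end{proposition}

\begin{proof}
The elements of $\cS_0$ are solutions, so $\cS_0$ is closed by Proposition~\ref{prop:compact}. For an element of $\cS$, let $\eps=\alpha\{0,\infty\}+\beta\{0,\infty\}$, and write $D=D^-+D^+$. The two sides of \eqref{eq:relaxed} differ in mass by at most $d^{-1}\E[D^+\min(\eps D,\eps^2D^2)]=o(\eps)$.

On $\cN_i$, the equality $\widehat X_i=\infty$ requires $D^+=1$ and an infinite $X_j$. The equality $\widehat X_i=0$ requires an infinite input $Y$, or else $D^-=1$ and $X_1=0$. Thus
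\[
\alpha\{\infty\}\le\gamma^+\alpha\{\infty\}+o(\eps),\qquad
\alpha\{0\}\le\gamma^-\alpha\{0\}+C\beta\{\infty\}+o(\eps),
\]
and symmetrically for $\beta$. By \eqref{eq:gamma} this gives $\eps\le o(\eps)$. Hence $\cS\setminus\cS_0=\cS\cap\{\eps\ge\eps_0\}$ for some $\eps_0>0$, and this set is closed because $\eps$ is upper semicontinuous.
\end{proof}

\section{The support of the Brown measure}\label{sec:support}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $X,Y$ denote inputs of the tree recursion. If $t>\kappa$, the bound $\widehat X_i\le V/t$ gives $\E X\le\eta/(t-\kappa)$, and likewise for $Y$. By \eqref{eq:F}, $F_\eta(t)\to1$. So $\mu$ is carried by the disk of radius $\sqrt\kappa$. Since $\mu$ is rotationally invariant, it remains to show that $F(t)<F(t')$ for all continuity points $0<t<t'<\kappa$ of $F$.

\medskip\noindent\emph{Step 1: tightness after rescaling.}
We first show that $\eta Y\to0$ in probability as $\eta\downarrow0$. Since $L(z)>-\infty$, we have $\E x_*^-=\eta^2\tau[(|A-z|^2+\eta^2)^{-1}]\to0$. Any limit point $(\alpha,\beta)$ of the laws of $X/\eta$ and $\eta Y$ is therefore a solution with parameters $(0,1,0)$ for which $V+t/U=\infty$ almost surely. Suppose that $b=\beta(0,\infty]>0$. As $U$ and $V$ are independent given the degrees, $\alpha=\delta_\infty$. Then $\widehat Y_j>0$ requires $D^-=1$ and a positive $Y_i$, so $b\le\gamma^-b$, a contradiction.

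Choose $\theta=\theta(\eta,t)$ so that the laws of $X/\theta$ and $\theta Y$ are balanced. Suppose that $\eta/\theta\ge c$ along a sequence. Then $\theta Y\to0$ and $\theta U\to0$, and $X/\theta\to0$ by balance. This contradicts $\widehat X_i/\theta\ge1/(\theta U+t/c)$. So $\eta/\theta\to0$, and by symmetry $\eta\theta\to0$. By Proposition~\ref{prop:compact}, the rescaled messages are tight in $(0,\infty)$.

\medskip\noindent\emph{Step 2: a monotonicity inequality.}
For positive probability vectors $x,x'$, let
\[
\mathcal E(x,x')=\sum_e(x'_e-x_e)\log\frac{x'_e(1-x'_e)}{x_e(1-x_e)}.
\]
If $y$ is a positive probability vector and $\sum_eh_e=0$, expanding the squares gives
\[
\sum_eh_e^2\Bigl(\frac1{y_e}-\frac1{1-y_e}\Bigr)=\sum_{e<f}\frac{(h_ey_f-h_fy_e)^2}{y_ey_f}\sum_{l\ne e,f}\frac{y_l}{1-y_l}.
\]
The nonnegativity of this form is the concavity theorem of \cite{Von}. Take $h=x'-x$ and integrate over $y$ in the segment $[x,x']$. For distinct $e,f,l$ we obtain
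\begin{equation}\label{eq:gain}
\mathcal E(x,x')\ge\tfrac12x_l\,(x'_ex_f-x_ex'_f)^2 .
\end{equation}

Now run the recursion at $t$ and $t'$ on the same tree, with the same $\eta$. Primes refer to $t'$, and $[\![f]\!]=f'-f$. An edge $e=(u\to v)$ has the same weight $x_e$ at both of its ends, and \eqref{eq:weights} gives
\[
\eta^2x_e(1-x_e)=x_*^+(u)\,x_*^-(v),\qquad \eta^2x_0(1-x_0)=t\,x_*^+x_*^- .
\]
Insert these identities into $\mathcal E$, and move each term involving $x_*^\pm(v)$ to $v$ by mass transport. This is allowed because $|\log x_*^\pm|$ and $|\log(1-x_*^\pm)|$ are at most $C_\eta+2\log(D^-+D^+)$. Since the entries of $[\![\mathbf x^\pm]\!]$ sum to zero, we get
\begin{equation}\label{eq:mono}
\sum_\pm\E\,\mathcal E(\mathbf x^\pm,\mathbf x'^\pm)
=2[\![\log t]\!]\,[\![F_\eta]\!]-\sum_\pm\E\Bigl([\![x_*^\pm]\!]\,\bigl[\!\bigl[\log\tfrac{x_*^\pm}{1-x_*^\pm}\bigr]\!\bigr]\Bigr)
\le2[\![\log t]\!]\,[\![F_\eta]\!].
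\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
Suppose that $F(t)=F(t')$. Along a sequence $\eta\downarrow0$, the rescaled pairs $(X,X')$ and $(Y,Y')$ converge in law on $(0,\infty)^2$. The limits satisfy the two recursions jointly, with $\eta^\pm=0$. By \eqref{eq:gain} and \eqref{eq:mono}, in the limit $\mathbf x^+=\mathbf x'^+$ on $\{D^+\ge2\}$ and $\mathbf x^-=\mathbf x'^-$ on $\{D^-\ge2\}$.

Since $x_1^+/x_2^+=Y_1/Y_2$, the independent variables $Y_1'/Y_1$ and $Y_2'/Y_2$ are equal. So $Y'=c^+Y$ for a constant $c^+$. Similarly $X'=c^-X$, and the outputs obey the same relations. The identity $x_1^+/x_0=Y_1V/t$ gives $c^+c^-=t'/t$. The identity $x_1^+/(1-x_1^+)=\widehat X_1Y_1$ gives $c^+c^-=1$. This contradicts $t<t'$.
\end{proof}

\section{The small singular values}\label{sec:small}

From now on we assume \eqref{H}. In this section $z$ is a fixed transcendental number with $t=|z|^2<\kappa$, so that $A'-z$ is invertible for every integer matrix $A'$. Constants may depend on $z$, and $n$ is large. Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of $M=A_n-z$.

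\begin{proposition}\label{prop:count}
There is $C$ such that, for every $k_0$, with probability at least $1-C/k_0$,
\[
\sigma_j\ge\exp\bigl(-C\log^3(2m/j)\bigr)\qquad\text{for all }k_0\le j\le n.
\]
\end{proposition}

Write $u_e$ and $v_e$ for the tail and head of an edge $e$, and set
\[
\Gamma_{ef}=(M^{-1})_{v_eu_f}.
\]
Let $e_1,\dots,e_m$ be the edges in uniformly random order, and let $\Gamma_k=(\Gamma_{e_ae_b})_{a,b\le k}$. We first show that $\Gamma_k$ has few large singular values. We then show that it would have many if $\sigma_{2k}$ were too small.

\subsection{Regularization at the free stubs}

Consider a partial matching with adjacency matrix $A'$, and call its unmatched stubs \emph{free}. Let $H'$ be the Hermitization of $A'-z$. Let $E$ be the matrix with one column per free stub: $\delta_u$ for an out-stub at $u$, and $\delta_{v'}$ for an in-stub at $v$. Then
\[
\sG_0:=E^*H'^{-1}E=\begin{pmatrix}0&B^*\\B&0\end{pmatrix},
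\]
where the entries of $B$ are the corresponding $(A'-z)^{-1}_{vu}$. Define
\[
\sG=E^*(H'-\ii EE^*)^{-1}E=\frac{\sG_0+\ii\sG_0^2}{1+\sG_0^2},\qquad
\cZ=|\det(H'-\ii EE^*)|=|\det(A'-z)|^2\det(1+B^*B).
\]
We have $\|\sG\|\le1$, and $\sG_{ss}=\ii p_s$ with $p_s\in[0,1)$. The sum of the $p_s$ over the free out-stubs equals their sum over the free in-stubs. We call $p_s/(1-p_s)$ the \emph{message} of the stub $s$.

Removing boundedly many edges changes $\sG$, on the stubs that were already free, by a matrix of bounded rank and norm at most $2$. Therefore
\begin{equation}\label{eq:lip}
\text{such a removal changes the vector $(p_s)$ by $O(1)$ in $\ell^1$.}
\end{equation}

Build the graph by adding $e_m,e_{m-1},\dots,e_1$ in turn. Each step joins a uniform pair of free stubs. When $k$ pairs remain, let $\cZ_k$ be the value of $\cZ$, and let $\alpha_k,\beta_k$ be the empirical laws of the messages of the free out-stubs and in-stubs. Put $\xi_k=(k/m,\alpha_k,\beta_k)$. This triple is balanced, and $\dist(\xi_k,\xi_{k+1})\le C/k$ by \eqref{eq:lip}.

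\begin{lemma}\label{lem:track}
For every $\eps>0$ there is $C$ such that, for $n\ge C$ and all $k\le m$,
\[
\Prob\bigl(\dist(\xi_l,\cS_0)\le\eps\text{ for all }k\le l\le m\bigr)\ge1-C/k .
\]
\end{lemma}

\begin{proof}
We may assume that $k$ is large. We claim that
\begin{equation}\label{eq:nearS}
\Prob(\dist(\xi_k,\cS)\ge\eps)\le C_\eps/k.
\end{equation}
Granting this, apply it with $\eps/2$ along a geometric sequence of times with ratio close to $1$. With probability $1-C/k$, all the $\xi_l$ with $l\ge k$ are then within $\eps$ of $\cS$. When no stub is matched, the messages are the outputs \eqref{eq:rec} with all inputs equal to $1$. So $\xi_m$ converges to the solution with $\rho=1$, which lies in $\cS_0$. By Proposition~\ref{prop:isolated}, for small $\eps$ the sets $\cS_0$ and $\cS\setminus\cS_0$ are more than $3\eps$ apart. Steps of size $C/k$ cannot cross this gap, and the lemma follows.

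We now prove \eqref{eq:nearS}. By compactness, the balanced triples at distance at least $\eps$ from $\cS$ are covered by finitely many sets $\{\Xi<-3\eps'\}$ with $\eps'>0$. Up to exchanging the two directions,
\[
\Xi(\rho,\alpha,\beta)=\int\varphi\dd\alpha-\Theta(\rho,\alpha,\beta),\qquad
\Theta=\frac1d\,\E\sum_i\varphi(\widehat X_i)\chi_i .
\]
Here $\varphi:[0,\infty]\to[0,1]$ is continuous. The cutoff $\chi_i\in[0,1]$ is a continuous function of the degrees and of the inputs other than $Y_i$. It has compact support in $\cN_i$ and vanishes when a degree exceeds some constant $D_0$. It suffices to treat one such set.

Fix an out-stub $i$ at a vertex $u$ with degrees at most $D_0$, and suppose that $i$ is free. Given this, $u$ has a loop with probability $O(1/m)$; we discard that event. Condition on which stubs of $u$ are free, and on the partial matching obtained by deleting $u$. In this smaller system, the former partners of the stubs of $u$ are uniformly chosen distinct free stubs. Let $g$ be the block of its matrix $\sG$ on these stubs. The off-diagonal entries of $g$ have mean square $O(1/k)$, since $\|\sG\|\le1$. By \eqref{eq:lip}, the empirical message laws of the smaller system are within $C/k$ of $\alpha_k,\beta_k$.

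Removing the regularization at these stubs replaces $g$ by $(1+\ii g)^{-1}g$. By Schur's formula, $\ii p_i$ is thus the top left entry of the inverse of
\[
\begin{pmatrix}J&Q\\gQ^*&1+\ii g\end{pmatrix},\qquad
J=\begin{pmatrix}-\ii f^+&-z\\-\bar z&-\ii f^-\end{pmatrix}.
\]
Here $f^\pm$ count the free stubs of $u$, and the two rows of $Q$ indicate the partners of its out-stubs and of its in-stubs.

Suppose first that $g=\ii\diag(p_s)$. Take as inputs the messages $p_s/(1-p_s)$, and the value $1$ for each free stub of $u$. The determinant of the displayed matrix is then $-(t+UV)\prod_s(1-p_s)$. Viewed as a polynomial in the $p_s$, it does not vanish on $\cN_i$. Moreover $p_i=V/(t+UV)$ with $U=1+U^{(i)}$, so the message of $i$ is $\widehat X_i$.

By uniform continuity near the support of $\chi_i$, the conditional expectation of $\varphi(p_i/(1-p_i))$ is therefore at least $\Theta_i-\eps'/2$ for large $k$. Here $\Theta_i$ is the mean of $\varphi(\widehat X_i)\chi_i$ when the inputs equal $1$ at the free stubs of $u$ and are independent with laws $\alpha_k,\beta_k$ at the others.

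Choose a Lipschitz function $\psi$ with $\one_{\Xi<-3\eps'}\le\psi\le\one_{\Xi<-2\eps'}$. By \eqref{eq:lip}, the conditioning above determines $\psi(\xi_k)$ up to $C/k$. Summing over $i$ gives
\[
\E\Bigl[\psi(\xi_k)\int\varphi\dd\alpha_k\Bigr]\ge\E\Bigl[\psi(\xi_k)\Bigl(\frac1k\sum_{i\text{ free}}\Theta_i-\frac{\eps'}2\Bigr)\Bigr]-\frac Ck ,
\]
with $\Theta_i=0$ at vertices of degree above $D_0$. The free out-stubs and in-stubs are independent uniform $k$-subsets. Apply the bounded differences inequality to the frequencies of the finitely many patterns of degrees and free stubs. This gives $\frac1k\sum_i\Theta_i\ge\Theta(\xi_k)-\eps'/2$ outside an event of probability $C/k$. Hence
\[
-2\eps'\,\E\psi(\xi_k)\ge\E[\psi(\xi_k)\Xi(\xi_k)]\ge-\eps'\,\E\psi(\xi_k)-C/k,
\]
which proves \eqref{eq:nearS}.
\end{proof}

\begin{lemma}\label{lem:few}
For every $\zeta>0$ there is $K$ such that, for $n\ge K$ and all $k\le m$, with probability at least $1-K/k$, fewer than $\zeta k$ singular values of $\Gamma_k$ exceed $K$.
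\end{lemma}

\begin{proof}
Let $\zeta'=\zeta/20$, and assume that $k$ is large. Joining two free stubs $i,j$ multiplies $\cZ$ by
\[
\Bigl|\det\Bigl(1+\begin{pmatrix}\sG_{ii}&\sG_{ij}\\\sG_{ji}&\sG_{jj}\end{pmatrix}\begin{pmatrix}\ii&1\\1&\ii\end{pmatrix}\Bigr)\Bigr|
=(1-p_i)(1-p_j)+p_ip_j+O(|\sG_{ij}|).
\]
The laws in $\cS_0$ are tight in $(0,\infty)$. So there are $c,\eps>0$ such that, if $l$ is large and $\dist(\xi_l,\cS_0)\le\eps$, then $\cZ_{l-1}/\cZ_l\ge c$ with conditional probability at least $1-\zeta'$. Call $l$ \emph{bad} if $\cZ_{l-1}/\cZ_l<c$. Apply Lemma~\ref{lem:track} at time $\lceil\zeta'k\rceil$, and Azuma's inequality. With probability $1-C/k$, at most $3\zeta'k$ indices $l\le k$ are bad.

At time $l$ we have $\det(A'-z)=\det M\det(1-\Gamma_l)$ and $B=\Gamma_l(1-\Gamma_l)^{-1}$. Consequently,
\[
\frac{2^l\cZ_l}{\cZ_0}=\det(W_l^*W_l),\qquad W_l=\sqrt2\begin{pmatrix}1-\Gamma_l\\\Gamma_l\end{pmatrix}.
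\]
Let $s_{l,1}\ge s_{l,2}\ge\cdots$ be the singular values of $W_l$. They are at least $1$, and we set $s_{l,j}=1$ for $j>l$. The matrix $W_{l-1}$ is $W_l$ with one column and two rows deleted, so $s_{l,j+3}\le s_{l-1,j}\le s_{l,j}$.

Let $b_l$ be the number of bad indices up to $l$. By these inequalities, the product $\prod_{j>3b_l}s_{l,j}^2$ does not increase at a bad index. It is multiplied by at most $2/c$ at any other index. At $l=k$ it is thus at most $(2/c)^k$. So at most $9\zeta'k+\zeta'k$ singular values of $W_k$, and hence of $\Gamma_k$, exceed $(2/c)^{1/\zeta'}$.
\end{proof}

\subsection{Approximate null vectors are spread out}

For $S\subset[n]$ let $d^-(S)=\sum_{v\in S}d_v^-\ge|S|$.

\begin{lemma}\label{lem:spread}
There are $\delta,c,C>0$ and events $\cU_k$, not depending on $z$, with $\Prob(\cU_k)\ge1-Ce^{-ck}$ and the following property. For $z\ne0$, put $\omega(k)=\exp(-C_z\log^3(2m/k))$ with $C_z$ large enough. Let $w$ map $[n]$ to a normed space, and let $S_\lambda=\{v:\|w_v\|\ge\lambda\}$. On $\cU_k$,
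\[
d^-(S_\lambda)\ge k\quad\text{and}\quad\max_u\|(Mw)_u\|\le\omega(k)\lambda
\qquad\Longrightarrow\qquad d^-(S_{\omega(k)\lambda})\ge\delta m .
\]
The same holds for $M^*$, with out-degrees.
\end{lemma}

\begin{proof}
Call $u$ \emph{lonely} for $S$ if $\one_{u\in S}+\#\{\text{edges from $u$ to $S$}\}=1$. Fix $s\le\delta m$, and put $x=s/m$ and $\eps=c/\log(1/x)$. We count the pairs $(S,O)$, where $d^-(S)=s$ and $O$ is a set of $s$ out-stubs, such that matching $O$ into $S$ leaves at most $\eps s$ lonely vertices. Give weight $a=x^{1/3}$ to each in-stub of $S$, weight $b=x^{2/3}$ to each stub of $O$, and weight $x$ to each lonely vertex. The number of pairs is at most $x^{-s-\eps s}\prod_ug_u$, where
\[
g_u=(1+b)^{d_u^+}-(1-x)d_u^+b+a^{d_u^-}\bigl((1+b)^{d_u^+}-1+x\bigr).
\]
Treating the cases $d_u^+b\le1$ and $d_u^+b>1$ separately, we get
\[
\log g_u\le xd_u^+\one_{d_u^-=1}+5(d_u^+)^2x^{4/3}.
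\]
Each pair is realized with probability $\binom ms^{-1}\le e\sqrt s\,(x/e)^s(1-x)^{-s}$. The expected number of realized pairs is therefore at most
\[
e\sqrt s\exp\bigl(-s(1-\gamma^--o(1)-C\delta^{1/3}-c)\bigr).
\]
By \eqref{eq:gamma}, this is at most $Ce^{-cs}$ for small $c$ and $\delta$. Let $\cU_k$ be the event that no such pair is realized for any $k\le s\le\delta m$, in the graph or in its reversal.

Suppose that $s=d^-(S_\lambda)\in[k,\delta m]$. At least $\eps s/2$ lonely vertices $u$ have $d_u^+\le2m/(\eps s)$. For each of them, exactly one term of $(Mw)_u=\sum_{u\to v}w_v-zw_u$ comes from $S_\lambda$. If $\|(Mw)_u\|\le\frac12\min(1,|z|)\lambda$, another term comes from a vertex $v\notin S_\lambda$ with $\|w_v\|\ge\lambda':=c_z\lambda\eps s/m$. A vertex $v$ appears in at most $d_v^-+1\le2d_v^-$ of these sums. Hence $d^-(S_{\lambda'})\ge(1+\eps/4)s$. After $O(\log^2(m/k))$ iterations we reach $\delta m$, and each iteration multiplies $\lambda$ by at least $(k/m)^{C}$.
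\end{proof}

Put $\widetilde\omega(k)=\omega(k/2)\sqrt{k/2n}$.

\begin{lemma}\label{lem:sample}
Let $k\le\delta m/4$, and fix a graph in $\cU_{k/2}$. Let $\mathcal V\subset\C^n$ be a subspace of dimension at least $2k$ on which $\|Mx\|\le\widetilde\omega(k)\|x\|$. Draw $k$ edges uniformly without replacement, avoiding a given set of at most $\delta m/4$ edges, and let $S$ be the set of their heads. With probability at least $1-e^{-ck}$, there is a subspace of $\mathcal V$ of dimension at least $\delta k/8$ on which $\|x|_S\|\ge\widetilde\omega(k)^2\|x\|$. The same holds for $M^*$, with tails.
\end{lemma}

\begin{proof}
Before each draw, let $\mathcal V'$ consist of the vectors of $\mathcal V$ that vanish at the heads already drawn. Let $w_v$ be the linear form $x\mapsto x_v$ on $\mathcal V'$. We have $\|w_v\|\le1$ and $\sum_v\|w_v\|^2=\dim\mathcal V'\ge k$. So at least $k/2$ vertices satisfy $\|w_v\|^2\ge k/2n$. Also $\|(Mw)_u\|\le\widetilde\omega(k)$ for all $u$. By Lemma~\ref{lem:spread}, the next head satisfies $\|w_v\|\ge\widetilde\omega(k)$ with probability at least $\delta/2$.

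With probability $1-e^{-ck}$ this happens $r\ge\delta k/4$ times, necessarily at distinct vertices. Consider the map that restricts vectors of $\mathcal V$ to these vertices. Its $r$ singular values are at most $1$, and by Gram--Schmidt their product is at least $\widetilde\omega(k)^r$. At least half of them are therefore at least $\widetilde\omega(k)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Take $K$ from Lemma~\ref{lem:few} with $\zeta=\delta^2/600$. Let $k\le\min(\delta m/4,n/2)$ be large, and put
\[
k'=\lfloor\delta k/16\rfloor,\qquad \eta_k=\widetilde\omega(k)^2\,\widetilde\omega(k')^2/(2K).
\]
Fix a graph in $\cU_{k'/2}$ with $\sigma_{2k}\le\eta_k$. Apply Lemma~\ref{lem:sample} to the span of the $2k$ lowest right singular vectors, and to the set $S$ of heads of $e_1,\dots,e_k$. It shows that the matrix formed by the rows of $M^{-1}$ indexed by $S$ has at least $2k'$ singular values of size at least $\Lambda=\widetilde\omega(k)^2/\eta_k$.

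Taking adjoints, there is a space of dimension $2k'$ of vectors $y$ such that $M^*y$ is supported on $S$ and $\|y\|\ge\Lambda\|M^*y\|$. Apply Lemma~\ref{lem:sample} for $M^*$ to this space, and to the set $S'$ of tails of $e_{k+1},\dots,e_{k+k'}$. The block $(M^{-1})_{S,S'}$ then has at least $\delta k'/8\ge2\zeta k$ singular values of size at least $\widetilde\omega(k')^2\Lambda=2K$.

This block is a submatrix of $\Gamma_{2k}$, and the two applications succeed with conditional probability $1-2e^{-ck}$. Lemma~\ref{lem:few} therefore gives $\Prob(\sigma_{2k}\le\eta_k)\le C/k$. Finally $\eta_k\ge\exp(-C\log^3(2m/k))$. We conclude by summing over dyadic values of $k$ and using the monotonicity of $\sigma_j$.
\end{proof}

\section{The least singular value}\label{sec:least}

\begin{proposition}\label{prop:least}
For every disk $\mathcal D$ and every $c>0$, we have $\int_{\mathcal D}\Prob\bigl(\|(A_n-z)^{-1}\|>e^{cn}\bigr)\dd z\to0$.
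\end{proposition}

We identify an edge with its out-stub, and we now regard $\Gamma_{ef}$ as a rational function of $z$.

\begin{lemma}\label{lem:generic}
Let $e_1,\dots,e_q$ be independent uniform edges. Let $\Phi$ be a nonzero homogeneous polynomial in $q^2$ variables, with rational coefficients. With high probability, $\Phi((\Gamma_{e_ae_b})_{a,b\le q})$ is not identically zero.
\end{lemma}

\begin{proof}
\emph{Step 1: growth.} Let $(Z_r)$ be the branching process whose offspring number is the out-degree of the owner of a uniform in-stub. These offspring laws are supported on $[1,\infty)$, are uniformly integrable in $n$, and converge to a law of mean $\kappa$. Let $R$ be the first $r$ with $Z_r\ge\sqrt n$, and let $h$ be a median of $R$.

If $\Prob(R\le r)\ge\eps$, the branching property gives $\Prob(R>r+j)\le\E(1-\eps)^{Z_j}$. Hence $R-h$ is tight. Since $Z_{r+j}/Z_r$ has bounded mean for fixed $j$, it follows that $Z_{h-j}/\sqrt n$ is bounded away from zero in probability for each $j$. With high probability $Z_{r+1}\ge(1+c)Z_r$ whenever $n^{1/5}\le Z_r\le\sqrt n$, by Hoeffding's inequality. The smaller generations have total expected size $O(n^{2/5})$. So, given $\eps>0$, we can fix $j$ such that $h^+=h-j$ satisfies $\sum_{r\le h^+}Z_r\le\eps\sqrt n$ with probability at least $1-\eps$. Define $h^-$ in the same way for the reversed graph.

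Explore $h^+$ layers of vertices forward from each head $v_{e_a}$, and $h^-$ layers backward from each tail $u_{e_b}$. Draw each partner uniformly among all $m$ opposite stubs. This agrees with the configuration model until a vertex is drawn twice, which happens within $N$ draws with probability at most $CN^2/n$. With probability $1-C\eps$, we thus reveal a forest made of $2q$ disjoint trees. Let $\partial_a^+$ be the set of out-stubs in the last layer of the $a$th forward tree. Let $\partial_b^-$ be the set of in-stubs in the last layer of the $b$th backward tree.

These sets have size of order $\sqrt n$, and the forest has $O(\sqrt n)$ stubs, in probability. By uniform integrability, for fixed $J$, the largest number of out-stubs reachable from one vertex in $J$ steps within the forest is $o_\Prob(\sqrt n)$. We condition on such a forest. Expanding the resolvent at infinity gives
\[
\Gamma_{e_ae_b}=-z^{-h^+-h^-}g_{ab},\qquad g_{ab}=\sum_{j\ge0}N_j(a,b)z^{-j},
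\]
where $N_j(a,b)$ counts the walks from $\partial_a^+$ to $\partial_b^-$ with $j$ interior vertices.

\medskip\noindent\emph{Step 2: Poisson limit.}
Fix $J$. A \emph{link} is a path between two unmatched stubs of the forest with at most $J$ interior vertices, all distinct and outside the forest. By \eqref{H}, the expected number of links through a vertex of degree above $D_0$ tends to zero as $D_0\to\infty$, uniformly in $n$.

For the other links we compute factorial moments. A connected union of links that uses $r$ stubs of the forest and has $l$ independent cycles has expected count $O(n^{1-r/2-l})$. So only disjoint links contribute. Along a subsequence, the numbers of links from $\partial_a^+$ to $\partial_b^-$ with $j\le J$ interior vertices therefore converge to independent Poisson variables. Their means are $\kappa^j\lim|\partial_a^+||\partial_b^-|/m>0$.

With high probability, no other walk contributes to these $N_j(a,b)$. Indeed, there are $O_\Prob(1)$ links. A walk that avoids the forest and repeats a vertex yields a link with a short cycle attached, which has probability $o(1)$. A walk that visits the forest joins the end of a link to the start of a link by at most $J$ forest edges. This also has probability $o(1)$, because the starts of links are exchangeable among the unmatched out-stubs of the forest.

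Hence the series $g_{ab}$ converge in law, coefficientwise, to independent atomless elements of $\mathbb Q[[1/z]]$. By Fubini's theorem, $\Phi$ is almost surely nonzero at the limit. This is an open condition, and $\eps$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:least}]
Let $P(z)=\det(z-A_n)$. Let $P_{ef}$ be the same polynomial after exchanging the heads of the edges $e$ and $f$. This switching is a rank-one perturbation, so
\begin{equation}\label{eq:ratio}
R_{ef}:=P_{ef}/P=1-\Gamma_{ee}-\Gamma_{ff}+\Gamma_{ef}+\Gamma_{fe}.
\end{equation}

\noindent\emph{Step 1: one switching.}
We claim that, for independent uniform $e,f$,
\begin{equation}\label{eq:switch}
\tfrac1n\log|R_{ef}|\to0\quad\text{in }L^1_{\rm loc}(\C),\text{ in probability.}
\end{equation}
Let $\mathcal K$ be the set of logarithmic potentials of probability measures with second moment at most $C$. It is compact in $L^1_{\rm loc}$. Since $\sum_j|\lambda_j|^2\le\sum_v(d_v^+)^2$, it contains $\phi=\frac1n\log|P|$ and $\phi_{ef}=\frac1n\log|P_{ef}|$.

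A subharmonic function on $\C$ has the same supremum on an open disk $\mathcal D$ as on its closure. By Hartogs' lemma \cite[Theorem~4.1.9]{Hor}, the map $\phi\mapsto\sup_{\mathcal D}\phi$ is therefore continuous on $\mathcal K$. By upper semicontinuity, these maps separate the points of $\mathcal K$. The pair $(\phi,\phi_{ef})$ is exchangeable. So it suffices to prove that, for each $\mathcal D$ and each $c>0$, the event
\[
\mathcal R_{ef}=\{\sup\nolimits_{\mathcal D}\phi_{ef}\le\sup\nolimits_{\mathcal D}\phi-2c\}
\]
has probability tending to zero.

Suppose that its probability is at least $\eps$ along a subsequence. Take independent uniform edges $e_0,\dots,e_\ell$ and $f_0,\dots,f_\ell$. By Jensen's inequality, all the events $\mathcal R_{e_af_b}$ hold together with probability at least $\eps^{(\ell+1)^2}$. Consider
\[
\Phi=\det\bigl(R_{e_af_b}-R_{e_af_0}-R_{e_0f_b}+R_{e_0f_0}\bigr)_{1\le a,b\le\ell}.
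\]
The first three terms of \eqref{eq:ratio} cancel in these differences, so $\Phi$ is a nonzero homogeneous polynomial in the entries of $\Gamma$. Expanding the determinant of a sum of two matrices, we see that $\Phi$ is an integer combination of products of two minors of $M^{-1}$. By Jacobi's identity for minors, $P^2\Phi$ belongs to $\mathbb Z[z]$ and has degree at most $2n$.

Let $\Omega=\{z\in\mathcal D:\phi(z)>\sup_{\mathcal D}\phi-c\}$. By compactness of $\mathcal K$, its area is bounded below by a positive constant that does not depend on $n$ or $\ell$. If all the $\mathcal R_{e_af_b}$ hold, then
\[
|P^2\Phi|\le\ell!\,4^\ell e^{(C-c\ell)n}\quad\text{on }\Omega .
\]
On the other hand, factoring a nonzero $Q\in\mathbb Z[z]$ of degree at most $2n$ gives
\[
\int_\Omega\log|Q|\dd z\ge2n\int_{|z|<1}\log|z|\dd z=-\pi n.
\]
For a large fixed $\ell$, it follows that $\Phi\equiv0$ with probability at least $\eps^{(\ell+1)^2}$. This contradicts Lemma~\ref{lem:generic} and proves \eqref{eq:switch}.

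\medskip\noindent\emph{Step 2: second differences of the resolvent.}
Now let $z$ be uniform in $\mathcal D$, and take four uniform edges $e_1,\dots,e_4$. Let $\Gamma$ be the corresponding $4\times4$ matrix. Permuting the four heads by a permutation matrix $\Pi$ multiplies $P$ by $\det(1+(\Pi-1)\Gamma)$. By \eqref{eq:switch}, applied at most three times, all these factors are $e^{o(n)}$ in probability.

Let $\mathcal W\subset\C^4$ be the space of vectors with sum zero. For an endomorphism $N$ of $\mathcal W$, extended by the identity on constants, $\det(1+(N-1)\Gamma)$ is a linear function of $\bigoplus_j\wedge^jN$. The representations $\wedge^j\mathcal W$ of $\mathfrak S_4$ are irreducible and pairwise inequivalent. Hence $\bigoplus_j\wedge^jN$ is a linear combination of the $\bigoplus_j\wedge^j\Pi$. Taking $N=1+(\delta_3-\delta_4)(\delta_1-\delta_2)^*$, we find that for every $c>0$, with high probability,
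\begin{equation}\label{eq:second}
|\Gamma_{e_1e_3}-\Gamma_{e_1e_4}-\Gamma_{e_2e_3}+\Gamma_{e_2e_4}|\le e^{cn}.
\end{equation}

\medskip\noindent\emph{Step 3: from most entries to all entries.}
Fix $k$ and a transcendental $z$, and let $\delta'=\min(\delta/2,n/3m)$. On $\cU_k$, the following holds for large $n$ and all $\Lambda\ge1$:
\begin{quote}
if $\|Mx\|_\infty\le1$, and $|x_{v_e}-x_{v_f}|\le\Lambda$ for all but a proportion $\delta'$ of the pairs $(e,f)$, then $\|x\|_\infty\le e^{cn}\Lambda$.
\end{quote}
Indeed, $x$ is within $\Lambda$ of a constant $x_\circ$ outside a set $S$ with $d^-(S)\le\delta'm$. At most $2\delta'm<n$ rows of $M$ meet $S$. Any other row $u$ gives $|(d_u^+-z)x_\circ|\le Cn\Lambda$. So $|x_v|\le C_zn\Lambda$ outside $S$.

Suppose that $\|x\|_\infty>e^{cn}\Lambda$, and let $S'=\{v:|x_v|\ge n^{-2}\|x\|_\infty\}$. If $d^-(S')<k$, then $M_{S',S'}$ is one of finitely many invertible matrices. This gives $\|x\|_\infty\le C_{z,k}(1+mn^{-2}\|x\|_\infty)$, which is impossible. If $d^-(S')\ge k$, Lemma~\ref{lem:spread} gives $|x_v|\ge\omega(k)n^{-2}\|x\|_\infty$ for some $v\notin S$, which is impossible too. This proves the statement, and the same proof applies to $M^*$.

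By \eqref{eq:second} and Markov's inequality, the statement applies to $x=M^{-1}(\delta_{u_{e_3}}-\delta_{u_{e_4}})$, with $\Lambda=e^{cn}$, for all but a vanishing proportion of the pairs $(e_3,e_4)$. For these pairs $\|x\|_\infty\le e^{2cn}$. The statement for $M^*$ then applies to every column of $(M^*)^{-1}$, and bounds all entries of $M^{-1}$ by $e^{3cn}$. Since $c$ and $k$ are arbitrary, the proof is complete.
\end{proof}

\section{Convergence of the empirical spectral measure}\label{sec:cv}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi_n(z)=\frac1n\log|\det(A_n-z)|$, and let $\phi_{n,\eta}\ge\phi_n$ be the left side of \eqref{eq:herm}. The functions $\phi_n$ are uniformly bounded in $L^2_{\rm loc}(\C)$. Convergence in probability for a uniform random $z$ in a bounded set therefore implies convergence in $L^1$ of that set.

Let $z$ be transcendental with $|z|^2<\kappa$. On the event of Proposition~\ref{prop:count},
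\[
\phi_{n,\eta}(z)-\phi_n(z)\le\frac{k_0}{2n}\log\Bigl(1+\frac{\eta^2}{\sigma_1^2}\Bigr)
+\frac12\int_0^1\log\bigl(1+\eta^2e^{C\log^3(C/x)}\bigr)\dd x .
\]
By Proposition~\ref{prop:least}, the first term tends to zero in probability when $z$ is uniform in the disk. The second tends to zero with $\eta$. Using \eqref{eq:herm}, let $n\to\infty$, then $\eta\downarrow0$, then $k_0\to\infty$. We obtain $\phi_n\to L$ in $L^1(\{|z|^2<\kappa\})$, in probability.

On an annulus $\{\sqrt\kappa<|z|<r\}$, Theorem~\ref{thm:tree} gives $L(z)=\log|z|$. There $(\phi_n-L)^+\to0$ in $L^1$ by \eqref{eq:herm}, while the integral of $\phi_n-L$ is nonnegative by Jensen's formula. Thus $\phi_n\to L$ in $L^1_{\rm loc}(\C)$, in probability. Taking Laplacians gives $\mu_{A_n}\to\mu$, and Theorem~\ref{thm:tree} identifies the support.
\end{proof}

\end{document}
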